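\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Trivial zeros of Goss $L$-series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

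\begin{abstract}
We prove Goss's conjecture that the non-classical trivial zeros of an abelian $L$-series in characteristic $p$ occur only at integers with bounded sum of $p$-adic digits. The result holds for every curve and at every place.
\end{abstract}

\section{Introduction and statement of the main results}

Let $X$ be a smooth projective geometrically connected curve over a finite field $\F_q$ of characteristic $p$. Let $K$ be its function field and $k$ the algebraic closure of $\F_q$ in $\overline K$. Write $\ell(j)$ for the sum of the $p$-adic digits of an integer $j\ge0$.

Fix a closed point $\infty$ of degree $d_\infty$ and a sign function at $\infty$. Let $A$ be the ring of functions regular away from $\infty$. Goss's exponentiation \cite[\S8.2]{G1} gives a homomorphism $I\mapsto I^1$ from the fractional ideals of $A$ to $\overline K^\times$, with $(a)^1=a$ for positive $a$. Put $I^j=(I^1)^j$. Let $\chi$ be a $\overline\Q_p^\times$-valued character of finite order of ${\rm Gal}(K^{\rm sep}/K)$, with reduction $\overline\chi$ valued in $k^\times$. For $j\geq0$ the product
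$$Z(\chi,j,T)=\prod_{P\ne\infty,\ \chi\text{ unramified at }P}\big(1-\overline\chi(P)P^jT^{\deg P}\big)^{-1}$$
is a polynomial. Its value at $T=1$ is the Goss $L$-value $L(\chi,-j)$.

\begin{defn}[{\cite[\S3]{G2}}]
If the twist of $\chi$ by the $j$-th power of the sign character is unramified at $\infty$, then $Z(\chi,j,T)$ is divisible by an Euler factor $1-\lambda T^{d_\infty}$ with $\lambda\in k^\times$. The zeros of this factor are the \emph{trivial zeros at $\infty$}. Such a zero is \emph{non-classical} if it is also a zero of the quotient.

If $\chi$ is unramified at a finite place $v$, the $v$-adic $L$-series at $-j$ is $(1-\overline\chi(v)v^jT^{\deg v})Z(\chi,j,T)$. The zeros of the first factor are the \emph{trivial zeros at $v$}. Such a zero is \emph{non-classical} if it is also a zero of $Z(\chi,j,T)$.

For a place $w$, let $N_w$ be the set of $j$ for which there is a non-classical trivial zero at $w$.
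\end{defn}

Thakur \cite{Th} discovered that $N_\infty$ can be nonempty. For $A=\F_2[x,y]/(y^2+y+x^5+x^3+1)$ and $\chi=1$, it contains every $j>0$ with $\ell(j)\le2$. Diaz-Vargas \cite{DV} found further examples. Goss \cite[Conjecture 1]{G2} conjectured the following statement, which we prove.

\begin{thm}\label{goss}
For all $X$, $\infty$ and $\chi$, and for every place $w$ of $K$, the function $\ell$ is bounded on $N_w$.
\end{thm}

The proof also treats the integers at which there is no trivial zero.

\begin{cor}\label{zeta}
There is a constant $\ell_0$ such that the following holds whenever $\ell(j)>\ell_0$. If $q^{d_\infty}-1$ divides $j$, then the order of $Z(1,j,T)$ at $T=1$ is the largest power of $p$ dividing $d_\infty$. Otherwise $\zeta_A(-j)=Z(1,j,1)\ne0$.
\end{cor}

\begin{defn}
A \emph{Hecke character of weight $j\in\Z$} with modulus $\mathfrak m$ is a homomorphism $\eta$ from the divisors of $X$ prime to $\mathfrak m$ to $\overline K^\times$, such that $\eta(\dv a)=a^j$ for $a\equiv1\bmod\mathfrak m$. We identify two characters if they agree at almost all closed points. We call $\eta$ \emph{unramified at $P$} if it has a modulus prime to $P$, and we put
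$$\Lambda(\eta,T)=\prod_{P\text{ unramified}}\big(1-\eta(P)T^{\deg P}\big)^{-1}.$$
A \emph{Dirichlet character} is a Hecke character of weight $0$ with values in $k^\times$.
\end{defn}

\begin{thm}\label{hecke}
Let $\rho$ be a Hecke character of weight one and $\chi$ a Dirichlet character. For $j>0$, $\Lambda(\chi\rho^j,T)$ is a polynomial. There is a constant $\ell_0$ such that it has no zero in $k$ when $\ell(j)>\ell_0$.
\end{thm}

\begin{rem}
For the zeta function of $\F_q[t]$, the trivial zeros at $\infty$ are simple; the Riemann hypothesis of Wan \cite{Wa} and Sheats \cite{Sh} gives much more. Thakur \cite{Th} proved nonvanishing at odd negative integers for class number one. Kramer-Miller and Upton \cite{KU} treat Goss's conjecture and this nonvanishing for zeta functions of ordinary curves, by means of Newton polygons. Theorem \ref{goss} has no hypothesis on the curve, the character or the place. We do not obtain an effective bound, and we do not consider non-abelian representations.
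\end{rem}

\begin{rem}
The proof uses the trace formula of Anderson \cite{An}. The shape of the exceptional sets in Section 4 is modelled on Derksen's theorem on linear recurrences \cite{De}. Measures on one-units were applied to such Dirichlet series by Sinnott \cite{Si}. Lemma \ref{mahler} uses Mahler's method \cite{Ma}, which Denis \cite{Den} applied to Carlitz logarithms. Lemma \ref{alg} is an algebraization statement in the manner of Hironaka--Matsumura \cite{HM} and Bost \cite{Bo}. Lemma \ref{universal} is a form of the known link between Hecke characters and rank one shtukas \cite{Gr}.
\end{rem}

In Section 2 we show that $v$-adic fixed vectors of the Cartier operator are algebraic, and deduce nonvanishing for negative exponents. In Section 3 we prove nonvanishing for a pair of positive fractional exponents. In Section 4 we show that zeros with unbounded digit sum would contradict one of these two results. Section 5 deduces Theorem \ref{goss}.

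\section{Cartier operators of Hecke characters}

For an $\F_q$-algebra $R$, let $\sigma$ be the $R$-linear endomorphism of $X_R=X\otimes R$ given by the $q$-Frobenius of $X$. A \emph{$\tau$-line} over $R$ is a line bundle $\sM$ on $X_R$, or on an open part of it, with a meromorphic map $\varphi:\sigma^*\sM\to\sM$ that is generically invertible. If $\varphi$ is invertible along a closed point $P$ of $X$, then $\varphi^{\deg P}$ acts on $\sM|_P$ by an element of $R^\times$. We call this the \emph{Frobenius at $P$}.

Let $\mathcal C$ be the $R$-linear Cartier operator. For a local parameter $z\in K$, it sends $z^i\,dz/z$ to $z^{i/q}\,dz/z$ if $q\mid i$, and to $0$ otherwise. Define $\Theta$ on $\sM^\vee\otimes\Omega$ by
$$\langle s,\Theta\omega\rangle=\mathcal C\langle\varphi\sigma^*s,\omega\rangle .$$
A \emph{solution} is a section with $\Theta\omega=\omega$. We have $\Res_{\sigma P}\mathcal C\omega=\Res_P\omega$. If $\omega$ and $\varphi$ have poles of order at most $n$ and $a$ at $P$, then
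\begin{equation}\label{pole}
\Theta\omega\text{ has a pole of order at most }\lceil(n+a)/q\rceil\text{ at }\sigma P .
\end{equation}

We use two known facts.
\begin{itemize}
\item[(K)] Let $R$ be finite or equal to $k$. The $\tau$-lines on $U\subset X$ with $\varphi$ invertible correspond to continuous characters $\pi_1(U)\to R^\times$, compatibly with Frobenius elements \cite[4.1.1]{Ka}, \cite[Ch.~10]{BP}.
\item[(T)] Let $U$ be affine and $\varphi$ regular on $U$. Then $\prod_{P\in U}\det_R(1-T\varphi\mid\sM|_P)^{-1}=\det_R(1-T\Theta)$. The last determinant is taken on a finite projective $\Theta$-stable module into which every section is eventually mapped \cite{An}, \cite[Ch.~8]{BP}.
\end{itemize}
Formula (T) is usually stated for free modules and reduced $R$. It holds in general: one extends $\varphi$ by zero to a free module, and the formula becomes a polynomial identity in the coefficients of $\varphi$.

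Fix a Hecke character $\rho$ of weight one. For a finite extension $E$ of $Kk$, let $Y$ be the smooth projective curve over $k$ with function field $E$. Let $x:Y\to X$ be the natural map, also regarded as a point of $X(E)$, and let $\Gamma$ be its graph.

\begin{lem}\label{universal}
For a suitable $E$ there is a $\tau$-line $\sL$ on $X\times Y$ with Frobenius $\rho(P)$ at almost all $P$, and with
$$\dv\varphi=\Gamma+D_0\times Y+X\times B,\qquad\deg B<0 .$$
For $\eta=\chi\rho^j$ with $\chi$ a Dirichlet character, there is a $\tau$-line $\sM(\eta)$, the product of $\sL^{\otimes j}$ and a $\tau$-line over $k$, with $\dv\varphi=j\Gamma+D\times Y+X\times jB$ and the following properties.
\begin{enumerate}
\item If $\eta$ is unramified at $P$, then $D$ vanishes over $P$ and the Frobenius at $P$ is $\eta(P)$.
\item If $\eta$ is ramified at $P$, then $D$ is positive at every point over $P$, and its part over $P$ is not in the image of $1-\sigma^*$.
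\end{enumerate}
\end{lem}

\begin{proof}
Choose $o\in X(k)$. On the Jacobian, $\sigma^*$ is dual to the Frobenius endomorphism, so $\sigma^*-1$ is an isogeny. Hence over some $E$, which we take to contain the values of $\rho$, there is a $\tau$-line with divisor $x-o$. Extend it to $X\times Y$.

Its Frobenius $\rho_1(P)$ is the product of the restrictions of $\varphi$ to the curves $O\times Y$, for $O$ over $P$. Therefore
\begin{equation}\label{divisor}
\dv\rho_1(P)=x^*P+\deg(P)B ,
\end{equation}
and $\deg B<0$. For a divisor $I$ of degree zero, a multiple of $I$ is the divisor of a function $\equiv1$ modulo the modulus of $\rho$. So $\dv\rho(I)=x^*I$. After multiplying $\varphi$ by an element of $E^\times$, the character $\rho/\rho_1$ thus takes values in $k^\times$.

Reduce at a point $y\notin{\rm supp}\,B$. The reduction of $\rho$ is a Dirichlet character by definition, and that of $\rho_1$ is one by (K). So $\rho/\rho_1$ is a Dirichlet character, and twisting by it gives $\sL$.

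Now twist $\sL^{\otimes j}$ by $\chi$. Changing the bundle over $P$ changes $D$ by an arbitrary element in the image of $1-\sigma^*$ supported over $P$. Let $\eta_y$ be the reduction of $\eta$ at a general point $y$. By (K), $D$ can be made zero over $P$ exactly when $\eta_y$ is unramified at $P$. On units at the modulus, the character $a\mapsto\eta(\dv a)a^{-j}$ has values in $k^\times$ and is unchanged by reduction. So $\eta_y$ is unramified at $P$ exactly when $\eta$ is, and then the Frobenius agrees with $\eta(P)$ at almost all $y$. At a ramified point, twisting by $\sO(-nP)$ with $n$ large makes $D$ positive.
\end{proof}

The computation of \eqref{divisor} applies at every $P$, after removing $D_0$ over $P$ by a function on $X_k$. In particular $\dv\eta(P)=j(x^*P+\deg(P)B)$ when $\eta$ is unramified at $P$. So for $j\ne0$ and distinct unramified points $P,P'$,
\begin{equation}\label{trans}
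\eta(P)^{\deg P'}/\eta(P')^{\deg P}\notin k .
\end{equation}

All these data are defined over a finite field $k_0$. Let $Q=q^a$ be a power of $\#k_0$ and let $\Fr$ be the $Q$-Frobenius of $Y$. Let $R$ be complete for an ideal $\mathfrak a$, and let $y_1,y_2\in Y(R)$ agree modulo $\mathfrak a$. Put
$$\sN(y_1,y_2)=\sL_{y_1}\otimes\sL_{y_2}^{-1}.$$
Its transition functions and its map $\varphi$ are $\equiv1\bmod\mathfrak a$. So its $c$-th power is defined for every $c\in\Z_p$. The divisor $D_0$ cancels in it.

For $r\ge1$, let $\Gamma_r\subset Y\times Y$ be the graph of $\Fr^r$. Let $\sO_r$ be the completed local ring at its generic point. The first projection identifies $\sO_r$ with $E[[\eps]]$. Let $\xi_0,\xi_1\in Y(\sO_r)$ be the two projections.

\medskip
\noindent\textbf{Reduction to a finite matrix.}
Let $R$ be a complete local noetherian ring with residue field $k$, and let $v$ be a closed point of $X$. Consider a $\tau$-line on $(X-v)\widehat\otimes R$ with $\varphi$ regular. Modulo the maximal ideal, the sections with a pole of order at most $n$ at $v$ are $\Theta$-stable for large $n$. By \eqref{pole}, $\Theta$ is locally nilpotent on the quotient.

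Hence the completed module of sections splits as $W'\oplus W''$, where $W'$ is finite free and the block of $1-\Theta$ on $W''$ is invertible. The Schur complement of this block is a square matrix over $R$. It has the same kernel and cokernel as $1-\Theta$, also after base change. By (T), the $L$-series converges at $T=1$, and its value there is a unit times the determinant of this matrix.

A compact operator on an orthonormalizable Banach module, or on a direct summand of one, has a similar reduction. One approximates it by an operator of finite rank.

\medskip
\noindent\textbf{Algebraic and analytic solutions.}
Fix $j\neq0$, $\eta=\chi\rho^j$, $c\in\Z_p$ and $m\ge1$. Over $R=\sO_r/(\eps^m)$ consider
$$\widetilde\sM=\sM\otimes\sN(\xi_1,\Fr^r\xi_0)^c,\qquad\sM=\sM(\eta).$$
Put $x_i=\sigma^ix$. These points are distinct. The map $\varphi$ has poles only at $x_0$ and $x_{ar}$, of orders at most $|j|$ and $m$.

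Put $n_0=0$, and take $n_1\geq|j|$ so large that $H^1(\sM^\vee\otimes\Omega(n_1x_1))=0$. Define $n_2,n_3,\ldots\geq1$ by the bound \eqref{pole}. Then $n_i=1$ for $i\ge N$, where $N>ar$ and
\begin{equation}\label{N}
q^N\le qQ^r(m+n_1).
\end{equation}
Put
$$D_{N'}=\sum_{i\le N'}n_ix_i,\qquad V_{N'}=H^0\big(X_R,\widetilde\sM^\vee\otimes\Omega(D_{N'})\big),\qquad V=\bigcup_{N'}V_{N'}.$$
Then $\Theta V_{N'}\subset V_{N'+1}$. For $N'\geq N$, $V_{N'+1}$ is free of rank one more than $V_{N'}$, and $\Theta$ maps $V_{N'+1}/V_{N'}$ isomorphically onto $V_{N'+2}/V_{N'+1}$. So $1-\Theta$ has the same kernel and cokernel on $V$ as the map $V_N\to V_{N+1}$. An \emph{algebraic solution} is a rational solution with poles only at the $x_i$, $i\ge1$. By \eqref{pole}, these are exactly the solutions in $V_N$.

Let $y\in Y(k)$ lie over the closed point $v$, and let $z\in K$ be a local parameter at $v$. Over the completion $E_y$ there is one residue disc for each point of $X(k)$ over $v$; we call that point its centre. The $x_i$ run cyclically through these discs, and $z(x_i)=z(x)^{q^i}$.

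For $|z(x)|<\delta\le1$, remove $\{|z|<\delta\}$ from each disc. Let $V_y(\delta)$ be the Banach space of sections of $\widetilde\sM^\vee\otimes\Omega$ on the remaining affinoid. We allow $\delta=1$ only if $y\notin{\rm supp}\,B$. Then $1-\Theta$ is Fredholm of index zero on $V_y(\delta)$. Indeed, $\Theta$ is compact if $\delta<1$. If $\delta=1$, the reduction above applies to each graded piece for $\eps$.

Call $y$ \emph{exceptional} if $\eta$ is unramified at $v$ and $\eta(v)=1$. This forces $x^*v+\deg(v)B=0$, so $y\in{\rm supp}\,B$.

\begin{lem}\label{mahler}
The space $V\otimes_EE_y$ is dense in $V_y(\delta)$. If $y$ is not exceptional, no nonzero $\Theta$-invariant $E$-linear form $u:V/\eps V\to E$ extends continuously to $V_y(\delta)/\eps$.
\end{lem}

\begin{proof}
We may work modulo $\eps$, keeping the $n_i$. Choose a rational section $\mathbf e$ of $\sM$ that generates it at the centres, and write $\varphi\sigma^*\mathbf e=b\mathbf e$. Choose an effective divisor $\Delta$ on $X_k$, away from $v$, such that $\sM^\vee\otimes\Omega(D_N-\Delta)$ has no cohomology.

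For a variable point $P$, let $\omega_P$ be the unique section of $\sM^\vee\otimes\Omega(D_N-\Delta+P)$ with $\Res_P\langle\mathbf e,\omega_P\rangle=1$. It depends rationally on $P$. Near the centres it is an analytic function with values in $V_y(\delta)$.

Let $u$ be a continuous form. Then $s(P)=u(\omega_P)$ is analytic near the centres. If $u$ kills $V$, then $s(x_i)=0$ for large $i$, so $s=0$. The Taylor coefficients of $\omega_P$ at the centres, together with $V_N$, span a space containing all sections with poles only over $v$. That space is dense, so $u=0$. This proves the first assertion.

Now let $u$ be continuous, invariant, and $E$-valued on $V$. The section $\Theta\omega_P-b(P)\omega_{\sigma P}$ lies in $V_{N+1}$, with coordinates rational in $P$. Therefore
\begin{equation}\label{func}
s=b\cdot\sigma^*s+g,\qquad g\in E(X).
\end{equation}

\emph{Step 1: $s$ is algebraic.} Let $d=\deg v$. Iterating \eqref{func} near a centre $O$ gives
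$$s(z)=b_d(z)s(z^{q^d})+g_d(z),\qquad b_d,g_d\in E(X).$$
Here $b_d(O)$ is $\eta(v)$ or $0$, so it is not $1$. Hence the Taylor coefficients of $s$ lie in $E$.

For large $i$ we have $s(x_i)=u(\omega_{x_i})\in E$. By \eqref{func}, its degree as a function on $Y$ is $O(q^i)$. For each $n$, choose $0\ne H\in E[z,w]$ of degree at most $n$ in each variable, with $H(z,s(z))=O(z^{n^2})$.

Suppose $H(z,s(z))\ne0$. Its value at $x_i$, for large $i$ with $x_i$ in the disc of $O$, is a nonzero element of $E$. This element has order at least $n^2q^i-O(1)$ at $y$. Its degree is at most $Cnq^i+O(1)$, with $C$ independent of $n$. This is impossible for $n>C$. So $s$ is algebraic over $E(X)$. It is separable, since $E((z))$ is separable over $E(z)$.

\emph{Step 2: $s$ is rational.} For $h\in\overline E(X)^\times$ put ${\rm wt}(h)=\sum_{i\in\Z}q^i\ord_{x_i}h$. Then ${\rm wt}(\sigma^*h)={\rm wt}(h)$ and ${\rm wt}(b_d)=dj\ne0$.

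Let $s$ have degree $n$ over $E(X)$. Then $\sigma^{d*}s=(s-g_d)/b_d$ also has degree $n$, so its minimal polynomial is the transform of that of $s$. The discriminant $h$ of the minimal polynomial of $s$ therefore satisfies $h=b_d^{n(n-1)}\sigma^{d*}h$. Comparing weights gives $n=1$. Weights also show that $s=b_d\sigma^{d*}s+g_d$ has only one rational solution. So $s$ is the same rational function near all the centres.

\emph{Step 3: $u=0$.} Take $N_1$ large. Suppose that $\omega\in V$ vanishes on $\Delta$ and has no pole at $x_i$ for $N<i\le N_1$. Then $\omega$ is a combination of the $\omega_{x_i}$ with $i>N_1$, and
$$u(\omega)=\sum_{i>N_1}\Res_{x_i}\langle s\mathbf e,\omega\rangle.$$
By the residue theorem, $u$ kills every $\omega\in V$ that vanishes to high order on a certain finite set.

So, over $\overline E$, we have $u=\sum_P\Res_P\langle t_P,\cdot\,\rangle$ with finitely many nonzero $t_P$. Here $t_P$ is a Laurent germ of $\sM$ modulo regular germs. At $x_i$, $i\geq1$, it is taken modulo germs vanishing to order $n_i$. The family $(t_P)$ is unique, by Serre duality and the fact that a nonzero rational section has finitely many zeros.

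Invariance of $u$ gives $t_P=\varphi\sigma^*t_{\sigma P}$. Thus the support of $(t_P)$ is finite and stable under $\sigma$, so it lies in $X(k)$. Suppose it meets, and hence contains, the points over some closed point. The orders of the $t_P$ there are negative and satisfy
$$\ord t_P=\ord_PD+q\ord t_{\sigma P}.$$
This contradicts Lemma \ref{universal}(2) at a ramified point. It is also impossible when $D$ vanishes there. So $u=0$.
\end{proof}

\begin{prop}\label{algebraic}
If $y$ is not exceptional, the solutions in $V_y(\delta)$ are the $E_y$-linear combinations of algebraic solutions. If $y$ is exceptional, the same holds after allowing simple poles at the centres in $V_N$.
\end{prop}

\begin{proof}
Let $n$ be the $E$-dimension of the kernel of $1-\Theta$ on $V$. The cokernel has dimension $n+m$, and it has a quotient isomorphic to $R$. This quotient gives a free $R$-module of rank one of invariant $E$-linear forms on $V$. Its socle is spanned by a form that factors through $V/\eps V$.

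By Lemma \ref{mahler}, that form is not continuous. The continuous invariant forms are an $R$-submodule. So they meet our free module trivially, also after extension to $E_y$. By density they form a space of dimension at most $n$. Since the index is zero, the kernel on $V_y(\delta)$ has dimension at most $n$, as required.

If $y$ is exceptional, then $x^*v+\deg(v)B=0$. So $\sN(\xi_1,\Fr^r\xi_0)$ has Frobenius $1$ at $v$, and $\widetilde\sM|_v$ has a generator $f$ fixed by $\varphi$. Enlarge $V$ by allowing simple poles at the centres, and use the invariant form $\sum_O\Res_O\langle f,\cdot\,\rangle$. Its reduction modulo $\eps$ is nonzero and kills the dense subspace $V$. So it is not continuous, and the same count applies.
\end{proof}

\begin{cor}\label{negative}
Let $j<0$, and let $y\notin{\rm supp}\,B$ lie over $v$. Remove the Euler factor at $v$ from $\Lambda(\chi\rho^j,T)$. The value of the resulting series at $T=1$ is nonzero in $E_y$.
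\end{cor}

\begin{proof}
Otherwise there is a nonzero solution in $V_y(1)$ for $m=1$. By Proposition \ref{algebraic} there is a nonzero algebraic solution $\omega$. Choose $y'$ at which $B$ is negative. Then $\varphi$ vanishes along $X\times y'$, and $\mathcal C$ does not decrease the order along this divisor. So $\Theta\omega$ has larger order than $\omega$ along $X\times y'$. This is a contradiction.
\end{proof}

\section{Fractional exponents}

Fix $\chi$, and fix $y_*\notin{\rm supp}\,B$ over a point $v_*$ outside the moduli of $\chi$ and $\rho$. Enlarge $k_0$ so that $y_*$ is rational and $\chi$ has values in $k_0$. Put $Q_0=\#k_0$. Let $\pi$ be a local parameter at $y_*$ over $k_0$, and let $\xi\in Y(k_0[[\pi]])$ be the corresponding point.

The Frobenius elements of $\sN(\xi,y_*)$ define a character $I\mapsto\langle I\rangle\in W=1+\pi k_0[[\pi]]$ on the divisors prime to $v_*$. Fix a class $j_0$ modulo $Q_0-1$. For $j\equiv j_0$ we have $\chi\rho^j=\eta_0\langle\cdot\rangle^j$, where $\eta_0$ is a fixed Dirichlet character.

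For a coset $\mathcal U$ of an open subgroup of $W$ put
$$\mu(\mathcal U)=\sum_{n\geq0}\ \sum_{\deg I=n,\ \langle I\rangle\in\mathcal U}\eta_0(I).$$
Here $I$ runs over the effective divisors prime to $v_*$ and to the conductor of $\eta_0$. The inner sum vanishes for large $n$. Indeed, by (K) the summand depends only on a ray class, and a ray class of large degree contains a multiple of $q$ effective divisors. So $\mu$ is a $k_0$-valued measure on $W$. For $c_i\in\Z_p$ define
$$F(c_1,\ldots,c_n)=\int_Wu(\pi_1)^{c_1}\cdots u(\pi_n)^{c_n}\,d\mu(u)\in k_0[[\pi_1,\ldots,\pi_n]].$$
This is the value at $T=1$ of the $L$-series on $X-v_*$ of the character $\eta_0\prod_i\langle\cdot\rangle(\pi_i)^{c_i}$.

\begin{prop}\label{fractional}
Let $c,c'\in\Z_{(p)}$ be positive and not integers. Suppose that $c+c'$ is an integer congruent to $j_0$. Then $F(c',c)\ne0$.
\end{prop}

We assume $F(c',c)=0$ for the rest of this section, and derive a contradiction.

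Let $e>1$ be the denominator of $c$. Choose a closed point $w\ne v_*$ outside the moduli of $\chi$ and $\rho$. Let $\Sigma\subset Y(k)$ consist of ${\rm supp}\,B$ and the points over $w$. Choose $Q$ so that $e(Q_0-1)$ divides $Q-1$ and the points of $\Sigma$ are rational over $\F_Q$. Put $j_r=c'+cQ^r$. This is a positive integer congruent to $j_0$.

For $y\in Y(\F_{Q^t})-\Sigma$, let $\rho_y$ be the reduction of $\rho$ at $y$, and put
$$\chi_{y,t}=\rho_y^{\,c(Q^t-1)}.$$
This Dirichlet character is unramified at $w$, and its order divides $e$. Let $G_t$ be the finite group generated by the $\chi_{y,t}$.

For $r\ge1$ and $\psi\in G_t$, consider the following $\tau$-line over $\sO_r$:
$$\sM(\psi\chi\rho^{j_r})\otimes\sN(\xi_1,\Fr^r\xi_0)^c .$$
Let $S_{r,\psi}$ be the inverse limit of its algebraic solutions modulo $\eps^m$.

We record solutions by their expansions at a point $O\in X(k)$ over $w$. Let $z$ be a local parameter at $w$, and put $d=\deg w$. The completed stalk at $O$ of a $\tau$-line that is invertible at $w$ has a generator $f$ which is an eigenvector of $\varphi^d$. It is unique up to a scalar. Explicitly, if $\varphi^d\mathbf e=b_d\mathbf e$, then
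\begin{equation}\label{germ}
f=\mathbf e\prod_{i\ge0}b_d(z^{q^{di}})/b_d(0).
\end{equation}
The \emph{$n$-jet} of $\omega$ is the vector of the first $n$ coefficients of $\langle f,\omega\rangle/dz$. Let $J_{r,\psi}^n\subset(\Frac\sO_r)^n$ be the span of the $n$-jets of $S_{r,\psi}$.

For $y\in Y(k)$, let $\sO_{r,y}=k[[\pi_0,\pi_1]]$ be the completed local ring of $Y\times Y$ at $(y,\Fr^ry)$. Choose the parameters so that $\Gamma_r$ has the equation $\eps=\pi_1-\pi_0^{Q^r}$. Both $\sO_{r,y}$ and $\sO_r$ embed in $E_y[[\eps]]$.

\begin{lem}\label{glue}
For $y\notin\Sigma$, the space $J^n_{r,\psi}\otimes E_y((\eps))$ comes from a subspace of $(\Frac\sO_{r,y})^n$. These subspaces coincide in the following cases:
\begin{enumerate}
\item for $y=y_*$, a fixed $\psi$, and all $r\geq1$;
\item for $y\in Y(\F_{Q^t})-\Sigma$ and the two pairs $(r+t,\psi)$ and $(r,\psi\chi_{y,t})$.
\end{enumerate}
The rank $\nu$ of $S_{r,\psi}$ is independent of $r$ and $\psi$, and $\nu\geq1$.
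\end{lem}

\begin{proof}
Let $v$ lie below $y$. On $X-v$ consider the following $\tau$-line over $\sO_{r,y}$:
\begin{equation}\label{bidisc}
\sM(\psi\chi\rho^{j_r})_y\otimes\sN(\xi_0,y)^{c'}\otimes\sN(\xi_1,\Fr^ry)^c .
\end{equation}
The map $\varphi^{ar}$ gives an isomorphism $\sN(\xi_0,y)^{Q^r}\simeq\sN(\Fr^r\xi_0,\Fr^ry)$. Since $j_r=c'+cQ^r$, the $\tau$-line \eqref{bidisc} becomes isomorphic modulo each $\eps^m$ to the one defining $S_{r,\psi}$.

The solutions of \eqref{bidisc} form the kernel of a square matrix over $\sO_{r,y}$. By Proposition \ref{algebraic}, the kernel of this matrix over $E_y[[\eps]]$ is $S_{r,\psi}\otimes E_y[[\eps]]$. This proves the first assertion.

Allowing poles at the ramified points gives no new solutions of \eqref{bidisc}. This follows from \eqref{pole} modulo each power of the maximal ideal, because $\varphi$ vanishes at those points. So by (K), the solutions and their jets depend only on the point $(y,\Fr^ry)$ and on the Dirichlet character $\psi\chi\rho_y^{j_r}$.

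In case (1) these data are independent of $r$. In case (2) they agree, because $j_{r+t}-j_r=cQ^r(Q^t-1)$ and $Q\equiv1\bmod e$. The relations (1) and (2) connect all pairs $(r,\psi)$, so the rank is constant. It is positive for $\psi=1$, since $F(c',c)=0$.
\end{proof}

For $y\in\Sigma$ and an integer $\kappa\ge1$, define the ring
$$\sA^\kappa_{r,y}=\Big\{\sum_m a_m\eps^m\in E_y[[\eps]]\ :\ \inf_m\big(\ord_ya_m+\kappa Q^rm\big)>-\infty\Big\}.$$
It contains $\sO_{r,y}$, $\pi_0^{-1}$ and $\pi_1^{-1}$.

\begin{lem}\label{growth}
For each $n$ there is $\kappa$, independent of $r$, $t$ and $\psi$, such that $J^n_{r,\psi}\otimes E_y((\eps))$ is defined over $\Frac\sA^\kappa_{r,y}$ for all $y\in\Sigma$.
\end{lem}

\begin{proof}
Let $v$ lie below $y$, with local parameter $z$. Take $\kappa_0$ larger than the ramification index of $x$ at $y$, and put
$$\sB=E_y\langle\eps/\pi_0^{\kappa_0Q^r}\rangle,\qquad\delta=|z(x)|^{1/(q+1)}.$$
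The circles $C_i=\{|z|=\delta^{q^i}\}$, $i\geq0$, in the discs over $v$ contain none of the points $x_0,x_1,\ldots$.

Use integral generators on the discs. The map $\varphi$ of $\sN(\xi_1,\Fr^r\xi_0)$ is then a product of three factors:
\begin{itemize}
\item a power of $\pi_1/\pi_0^{Q^r}$;
\item an integral unit $\equiv1\bmod\eps$;
\item on one disc, the function $(z-z(\xi_1))/(z-z(x_{ar}))$.
\end{itemize}
Over $\sB$ it therefore differs from $1$ by an element of norm less than $1$, both on the affinoid of $V_y(\delta)$ and on every $C_i$. So the $c$-th power is defined over $\sB$. Since $j_r>0$ and $D\ge0$, the full map $\varphi$ is bounded on all the $C_i$ by one constant $M\geq1$.

The operator $\Theta$ is compact over $\sB$, so its solutions form the kernel of a square matrix over $\sB$. They span all solutions over $E_y[[\eps]]$. Let $\omega=\sum\omega_m\eps^m$ be one of them.

By Proposition \ref{algebraic}, $\omega_m$ extends meromorphically to the discs. Its poles lie at $x_1,\ldots,x_N$, with $N$ as in \eqref{N} for $\eps^{m+1}$, apart from at most simple poles at the centres. Measure differentials against $dz/z$. The norm of $\mathcal C\omega$ on $C_{i+1}$ is at most the norm of $\omega$ on $C_i$. So the equation $\Theta\omega=\omega$ gives
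$$\|\omega_m\|_{C_i}\le{\rm const}\cdot M^i\,|\pi_0|^{-\kappa_0Q^rm}.$$

None of $x_1,\ldots,x_N$ lies inside $C_{N+2}$. So for $0\le l\le n$, the coefficient of $z^l\,dz/z$ in $\omega_m$ at a centre is bounded by
$${\rm const}\cdot M^{N+2}\,|\pi_0|^{-\kappa_0Q^rm}\,|z(x)|^{-nq^{N+2}}.$$
By \eqref{N}, $M^N$ grows polynomially in $m$, and $q^{N+2}\le q^3Q^rm+O(1)$. Hence these Laurent coefficients of $\omega$ lie in $\sA^\kappa_{r,y}$, for a $\kappa$ depending only on $n$ and $\kappa_0$.

The coefficients of the product in \eqref{germ} lie in $\sB$. If $v\ne w$, the Taylor coefficients of $\omega$ at $O$ lie in $\sB$ as well. So in all cases the $n$-jet of $\omega$ and its residues at the centres lie in $\sA^\kappa_{r,y}$. By Proposition \ref{algebraic}, $S_{r,\psi}\otimes E_y[[\eps]]$ is cut out by the vanishing of these residues. The lemma follows.
\end{proof}

Suppose $n$ is so large that $\dim J^n_{1,1}=\nu$. By Lemma \ref{glue}, all the $J^n_{r,\psi}$ then have dimension $\nu$, and the same Pl\"ucker coordinates vanish on all of them. Fix a nonvanishing coordinate. A \emph{Pl\"ucker ratio} is the quotient of another coordinate by this one. It is a family $\Phi_{r,\psi}\in\Frac\sO_r$.

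\begin{lem}\label{regular}
Given $t$ and $n$, there is $s$ with the following property. For $r\ge s$ and $\psi\in G_t$, every $\Phi_{r,\psi}$ lies in $\sO_{r,y}$ for all but finitely many $y$.
\end{lem}

\begin{proof}
At $y_*$ the matrix attached to \eqref{bidisc} has generic corank $\nu$. Choose a nonzero minor of maximal size. Cramer's rule gives a basis of the kernel, and the fixed Pl\"ucker coordinate of this basis is nonzero. A nonzero element of $k[[\pi_0,\pi_1]]$ is divisible by only finitely many of the elements $\pi_1-\pi_0^{Q^r}$. So for large $r$, the solutions modulo $\eps$ have dimension $\nu$, and the fixed coordinate does not vanish on them. By Proposition \ref{algebraic} and \eqref{pole}, these solutions are defined over $E$ and lie in $H^0(X_E,\sM^\vee\otimes\Omega)$.

Now reduce \eqref{bidisc} at the closed point of $\sO_{r,y}$, for $y\notin\Sigma$. Since $j_r>0$, the map $\varphi$ is regular over $v$ and vanishes at $x(y)$. So by \eqref{pole} the solutions lie in $H^0(X_k,\sM_y^\vee\otimes\Omega)$. For almost all $y$ they therefore have dimension $\nu$, with nonzero fixed coordinate.

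For such $y$ the matrix over $\sO_{r,y}$ has corank $\nu$ both generically and at the closed point. Its kernel is then a free direct summand, and the fixed coordinate is a unit.
\end{proof}

\begin{lem}\label{alg}
Given $\kappa$, the following holds for all large $t$ and all $s\geq1$. Let $H_r\in\Frac\sO_r$, for $r=s$ and $r=s+t$, satisfy these conditions:
\begin{enumerate}
\item $H_r\in\Frac\sO_{r,y}$ for all $y\notin\Sigma$, and $H_r\in\sO_{r,y}$ for almost all $y$;
\item $H_s=H_{s+t}$ in $\Frac\sO_{s,y}=\Frac\sO_{s+t,y}$ for all $y\in Y(\F_{Q^t})-\Sigma$;
\item $H_r\in\Frac\sA^\kappa_{r,y}$ for $y\in\Sigma$.
\end{enumerate}
Then $H_s$ is a rational function on $Y\times Y$.
\end{lem}

\begin{proof}
Let $g$ be the genus of $Y$. Put
$$C=\kappa\#\Sigma+2g,\qquad\beta=\frac1{10(C+1)},\qquad\vartheta=\frac{\#(Y(\F_{Q^t})-\Sigma)}{Q^t}.$$
Then $\vartheta\to1$ as $t\to\infty$. Fix $o\in\Sigma$. For large $n$ put $n'=\lfloor\beta nQ^{s+t}\rfloor$. Consider
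$$\Psi_r=A_1+A_2H_r,\qquad A_1,A_2\in H^0(Y,\sO(n'o))\otimes H^0(Y,\sO(no)).$$
The pairs $(A_1,A_2)$ form a space of dimension $2\beta Q^{s+t}n^2+O(n)$. Implied constants do not depend on $n$, $A_1$ or $A_2$.

Suppose $\Psi_s\ne0$. Then $\Psi_{s+t}\neq0$ by (2). Let $m_1$ and $m_2$ be their orders in $\eps$; they are bounded below. The conormal bundle of $\Gamma_r$ has degree $(2g-2)Q^r$. If $\Psi_r$ has order $m$, its leading coefficient is a rational section of the $m$-th power of this bundle.

By (1) and (3), the poles of this section are bounded by a divisor of degree $n'+nQ^r+\kappa\#\Sigma\,Q^rm+O(1)$. So the section belongs to a fixed line bundle of degree at most
\begin{equation}\label{deg}
n'+nQ^r+CQ^rm+O(1).
\end{equation}

At each of the $\vartheta Q^t$ points in (2), the curves $\Gamma_s$ and $\Gamma_{s+t}$ meet with multiplicity $Q^s$. So the leading coefficient of $\Psi_s$ vanishes there to order at least $Q^sm_2-O(1)$. That of $\Psi_{s+t}$ vanishes there to order at least $Q^sm_1-O(1)$. Comparing with \eqref{deg} and dividing by $Q^{s+t}$, we get
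\begin{align*}
\vartheta m_2&\le\beta n+Q^{-t}(n+Cm_1)+O(1),\\
\vartheta m_1&\le(1+\beta)n+Cm_2+O(1).
\end{align*}
Since $1+\beta(1+C)=1.1$, it follows that $m_1\le1.2n+O(1)$ once $t$ is large in terms of $C$ and $Y$.

Filter the space of all $\Psi_s$ by the order in $\eps$. By \eqref{deg}, its dimension is at most
$$1.2\big(\beta+(1+1.2C)Q^{-t}\big)Q^{s+t}n^2+O(n).$$
For large $t$ and $n$ this is less than the dimension of the space of pairs. So $A_1+A_2H_s=0$ for some nonzero pair, and $H_s=-A_1/A_2$.
\end{proof}

Let $\mathcal H$ be the group of rational functions on $Y\times Y$ whose divisor on $(Y-\Sigma)^2$ is divisible by $e$, taken modulo $e$-th powers. This is the finite group $H^1((Y-\Sigma)^2,\mu_e)$. Let $h$ be its order.

\begin{lem}\label{finite}
Given $n$ as above, for all large $t$ there is a subgroup $G'\subset G_t$ of index at most $e^h$ such that $J^n_{r,\psi}$ depends only on $r$ and $\psi G'$.
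\end{lem}

\begin{proof}
Take $\kappa$ from Lemma \ref{growth}, then $t$ as in Lemma \ref{alg}, then $s$ from Lemma \ref{regular}. For a Pl\"ucker ratio $\Phi$ and a character $\alpha:G_t\to k^\times$, put
$$\Phi^\alpha_r=\sum_{\psi\in G_t}\alpha(\psi)^{-1}\Phi_{r,\psi}.$$
By Lemma \ref{glue}, all the $\Phi_r^\alpha$ agree at $y_*$. At $y\in Y(\F_{Q^t})-\Sigma$ we have
\begin{equation}\label{mono}
\Phi^\alpha_{r+t}=\alpha(\chi_{y,t})\,\Phi^\alpha_r .
\end{equation}
Suppose $\Phi^\alpha\neq0$. Lemma \ref{alg} applies to $(\Phi^\alpha_r)^e$. So $(\Phi^\alpha_s)^e$ is a rational function $H$ on $Y\times Y$. Comparing at $y_*$ gives $(\Phi^\alpha_r)^e=H$ for every $r$.

We claim that $H$ defines a class in $\mathcal H$. It is an $e$-th power in $\Frac\sO_{r,y}$ for all $r$ and all $y\notin\Sigma$. So it suffices to show that each irreducible curve $\mathcal Z$ meeting $(Y-\Sigma)^2$ passes through some point $(y,\Fr^ry)$ with $y\notin\Sigma$.

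This is clear for a fibre of either projection. For any other curve, $\mathcal Z\cdot\Gamma_r\to\infty$ by the Castelnuovo--Severi inequality. The local intersection numbers at the points $(y,y)$, $y\in\Sigma$, stay bounded, because $\pi_1$ does not divide the local equation of $\mathcal Z$. This proves the claim.

Suppose two nonzero families $\Phi^\alpha$ and $\Phi'^{\alpha'}$ give the same class. Then their quotient is a rational function at $y_*$, and hence along every $\Gamma_r$. By \eqref{mono}, $\alpha=\alpha'$.

So at most $h$ characters $\alpha$ occur, for all Pl\"ucker ratios together. Let $G'$ be the intersection of their kernels. The order of $G_t$ is prime to $p$, so Fourier inversion proves the lemma.
\end{proof}

\begin{lem}\label{distinct}
If $\psi'/\psi$ is ramified at some point, then $J^n_{1,\psi}\ne J^n_{1,\psi'}$ for large $n$.
\end{lem}

\begin{proof}
Otherwise the full expansions at $O$ of the two solution spaces span the same subspace. So there are solutions $\omega$ and $\omega'$, both nonzero modulo $\eps$, for which $\langle f,\omega\rangle$ and $\langle f',\omega'\rangle$ are proportional.

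Modulo $\eps$, the germ $f'\otimes f^{-1}$ is then a rational section $\mathbf e$ of the $\tau$-line of $\psi'/\psi$ over $E$. It is an eigenvector of $\varphi^d$. Write $\varphi\sigma^*\mathbf e=b\mathbf e$. Then $\prod_{i<d}\sigma^{i*}b$ is constant, so $\sigma^{d*}b=b$. Hence $b$ is constant. Thus $(\psi'/\psi)(P)=b^{\deg P}$ for almost all $P$, and $\psi'/\psi$ is unramified.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fractional}]
For large $t_0$, we can choose more than $e^h$ points $y\in Y(\F_{Q^{t_0}})-\Sigma$ with the following property. They lie over distinct closed points $v$, outside the modulus of $\rho$, with residue field $\F_{Q^{t_0}}$.

On the units at $v$, the character $\chi_{y,t_0}$ is given by $u\mapsto u(y)^{\pm c(Q^{t_0}-1)}$. It is ramified at $v$, because $c\notin\Z$. It is unramified at the other chosen points. By Lemma \ref{distinct}, we can fix $n$ so that the spaces $J^n_{1,\chi_{y,t_0}}$ have dimension $\nu$ and are pairwise distinct.

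Let $t$ be a large multiple of $t_0$ with $t/t_0\equiv1\bmod e$. Then $\chi_{y,t}=\chi_{y,t_0}$, so all these characters lie in $G_t$. By Lemma \ref{finite} they give at most $e^h$ distinct spaces. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{hecke}}

We keep the notation $\mu$ and $F$ of Section 3. Put $\mathcal P=\Z_p-Q_0\Z_p$, which is a compact set.

\begin{lem}\label{many}
There is $n_*$ such that $F(c_1,\ldots,c_n)\ne0$ for all $n\ge n_*$ and all $c_1,\ldots,c_n\in\mathcal P$.
\end{lem}

\begin{proof}
By Corollary \ref{negative}, $\mu\ne0$. Choose $N$ such that $\mu$ is nonzero on $W$ modulo $\pi^N$. Let $N'\ge NQ_0$ be a power of $p$, and let $\overline W$ be the finite group $W$ modulo $\pi^{N'}$.

For $c\in\mathcal P$, let $U_c$ be the space of $k_0$-valued functions on $\overline W$ spanned by the coefficients of $u^c$ modulo $\pi^{N'}$. It contains $1$ and depends only on $c$ modulo $N'$. Moreover $u^c$ modulo $\pi^{N'}$ determines $u$ modulo $\pi^N$. So the algebra generated by $U_c$ contains every function of $u$ modulo $\pi^N$, and $\mu$ does not annihilate it. This algebra is spanned by products of $\#\overline W$ elements of $U_c$.

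If $n\ge N'\#\overline W$, then $\#\overline W$ of the $c_i$ are congruent to one $c$ modulo $N'$. Set the other variables $\pi_i$ equal to zero. The coefficients of the resulting series include the integrals of a spanning set of these products. So the series is nonzero.
\end{proof}

\begin{lem}\label{shape}
Let $j^{(1)},j^{(2)},\ldots$ be positive integers with $F(j^{(\lambda)})=0$. After passing to a subsequence, there are $c_1,\ldots,c_n\in\mathcal P\cap\Q$ with $F(c_1,\ldots,c_n)=0$ and
$$j^{(\lambda)}=\sum_{i=1}^nc_iQ_0^{m_i(\lambda)},\qquad m_1\geq0,\qquad m_{i+1}(\lambda)-m_i(\lambda)\to\infty .$$
\end{lem}

\begin{proof}
We construct the $c_i$ inductively, starting with $l=0$. Suppose that
$$j^{(\lambda)}=\sum_{i\le l}c_iQ_0^{m_i}+y^{(\lambda)}Q_0^{m_{l+1}},\qquad y^{(\lambda)}\in\mathcal P,$$
where all gaps $m_{i+1}-m_i$ tend to infinity. Pass to a subsequence along which $y^{(\lambda)}$ converges to some $c_{l+1}\in\mathcal P$.

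For $u\in W$ we have $u(\pi)^{Q_0^m}=u(\pi^{Q_0^m})$. So $F(c_1,\ldots,c_l,y^{(\lambda)})$ vanishes under the substitution $\pi_i=\pi^{Q_0^{m_i}}$. For large $\lambda$, this series agrees with $F(c_1,\ldots,c_{l+1})$ modulo any given power of $\pi_{l+1}$.

Suppose $F(c_1,\ldots,c_{l+1})\ne0$. Take its least monomial for the lexicographic order that compares the exponent of $\pi_{l+1}$ first, then that of $\pi_l$, and so on. For large gaps, this monomial gives the unique term of lowest order after the substitution. This is impossible, so $F(c_1,\ldots,c_{l+1})=0$.

If $y^{(\lambda)}=c_{l+1}$ infinitely often, we pass to that subsequence and stop. Otherwise we write $(y^{(\lambda)}-c_{l+1})Q_0^{m_{l+1}}$ as an element of $\mathcal P$ times $Q_0^{m_{l+2}}$. Then $m_{l+2}-m_{l+1}\to\infty$, and we continue. By Lemma \ref{many} the process stops.

It remains to prove rationality. Let $\theta:\Q_p/\Q\to\Q$ be a $\Q$-linear form. Then $\sum_i\theta(c_i)Q_0^{m_i(\lambda)}=0$ for all $\lambda$. Since the gaps tend to infinity, every $\theta(c_i)$ is zero. So $c_i\in\Q$.
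\end{proof}

We now prove the theorem. Let $j>0$ and $\eta=\chi\rho^j$. By (T), $\Lambda(\eta,T)(1-\eta(P)T^{\deg P})$ is a polynomial for each unramified $P$. By \eqref{trans}, the Euler factors at two such points are coprime. So $\Lambda(\eta,T)$ is a polynomial.

Take $P=v_*$. The reduction of this polynomial at $y_*$ has constant term $1$ and depends only on $j$ modulo $Q_0-1$. So only finitely many $\zeta\in k$ occur as zeros of the $\Lambda(\chi\rho^j,T)$. Replacing $\chi$ by $\chi\zeta^{\deg}$ and enlarging $k_0$, it suffices to treat $\zeta=1$ and a single class $j_0$.

Suppose that $\Lambda(\chi\rho^{j^{(\lambda)}},1)=0$ with $j^{(\lambda)}\equiv j_0$ and $\ell(j^{(\lambda)})\to\infty$. Then $F(j^{(\lambda)})=0$, and Lemma \ref{shape} applies. Fix one member $j=\sum_ic_iQ_0^{m_i}$ of the subsequence. Each $c_i$ is nonzero, so there are three cases.

\emph{Some $c_i$ is negative.} Choose a large $M$ such that $c_i(Q_0^M-1)$ is an integer divisible by $Q_0-1$. Then
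$$j'=j+c_iQ_0^{m_i}(Q_0^M-1)$$
is a negative integer congruent to $j_0$. Substitute $\pi_i=\pi^{Q_0^{m_i+M}}$ and $\pi_l=\pi^{Q_0^{m_l}}$ for $l\ne i$ in $F(c_1,\ldots,c_n)=0$. This gives $F(j')=0$, contrary to Corollary \ref{negative}.

\emph{All the $c_l$ are positive, and some $c_i$ is not an integer.} Put $c=c_iQ_0^{m_i}$ and $c'=j-c$. Both are positive elements of $\Z_{(p)}$, and neither is an integer. Replace $\pi_i$ by the $Q_0^{m_i}$-th power of one variable. For $l\neq i$, replace $\pi_l$ by the $Q_0^{m_l}$-th power of a second variable. This gives $F(c',c)=0$, contrary to Proposition \ref{fractional}.

\emph{All the $c_i$ are positive integers.} Then $\ell(j^{(\lambda)})\le\sum_i\ell(c_i)$ for all $\lambda$, contrary to our assumption.

Theorem \ref{hecke} follows. \qed

\section{Proof of Theorem \ref{goss}}

The map $\rho(I)=I^1$ is a Hecke character of weight one with modulus $\infty$. Put $\eta=\overline\chi\rho^j$, with $j>0$. Then
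\begin{equation}\label{complete}
Z(\chi,j,T)=\Lambda(\eta,T)\prod_{P}\big(1-\eta(P)T^{\deg P}\big).
\end{equation}
The product is over the points $P$ at which $\eta$ is unramified, and such that either $P=\infty$ or $\chi$ is ramified at $P$.

We have $\rho((a))=a/{\rm sgn}(a)$. So $\eta(\infty)\in k^\times$ whenever it is defined. For $P\neq\infty$, a power of $\rho(P)$ is a nonconstant element of $K$, so $\eta(P)\notin k$.

By Theorem \ref{hecke}, when $\ell(j)$ is large, the zeros of \eqref{complete} in $k$ all come from the factor at $\infty$. There are at most $d_\infty$ of them, counted with multiplicity. The trivial factor $1-\lambda T^{d_\infty}$, when it is present, already accounts for $d_\infty$ of them. So no trivial zero at $\infty$ is non-classical.

For $\chi=1$, the character $\eta$ is unramified at $\infty$ exactly when $q^{d_\infty}-1$ divides $j$. In that case $\eta(\infty)=1$. This proves Corollary \ref{zeta}.

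Now let $v$ be a finite place at which $\chi$ is unramified. Choose $\alpha\in\overline K$ with $\alpha^{\deg v}=\rho(v)$. Then $\rho'=\rho\cdot\alpha^{-\deg}$ is again a Hecke character of weight one. The trivial zeros at $v$ have the form $T=\zeta\alpha^{-j}$ with $\zeta\in k^\times$, and
$$\Lambda(\eta,\zeta\alpha^{-j})=\Lambda(\overline\chi\rho'^{\,j},\zeta).$$
By Theorem \ref{hecke} applied to $\rho'$, this is nonzero when $\ell(j)$ is large. The remaining factors in \eqref{complete} have $P\ne v$. By \eqref{trans}, they do not vanish at $\zeta\alpha^{-j}$. So $\ell$ is bounded on $N_v$. \qed

\end{document}
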